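\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.05in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cD}{\mathcal D}
\newcommand{\cR}{\mathcal R}
\newcommand{\ls}{\lesssim}
\newcommand{\gs}{\gtrsim}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Energy-critical NLS on flat three-tori]{Global well-posedness and sub-exponential growth of Sobolev norms for the energy-critical NLS on every flat three-torus}
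\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the defocusing quintic Schr\"odinger equation is globally well-posed in $H^1$ on every flat three-dimensional torus, rectangular or not. For data of any size in $H^s$, $s>1$, the $H^s$ norm grows at most like $\exp(C|t|^{4/7})$. On rational tori only an exponential bound was known, even for small energy. If the shape of the torus lies outside a set of Hausdorff dimension zero, the growth is at most polynomial, with an exponent independent of the energy. This answers a question of Y.~Deng.
\end{abstract}

\maketitle

\section{Introduction}

After a linear change of variables, any flat three-torus becomes $\T^3=(\R/2\pi\Z)^3$ with Laplacian $\Delta=\nabla\cdot A\nabla$, where $A$ is a positive definite symmetric matrix. Rectangular tori correspond to diagonal $A$. We study
\begin{equation}\label{nls}
 i\partial_tu+\Delta u=f(u):=|u|^4u,\qquad u(0)=u_0\in H^1(\T^3).
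\end{equation}
Put $Q(\xi)=\xi\cdot A\xi$ and $\la\xi\ra=(1+Q(\xi))^{1/2}$, and define the $H^s$ norm with the weight $\la\xi\ra^s$. The sum of the mass and the energy is
\[
 \cE(u)=\tfrac12\|u\|_{H^1}^2+\tfrac16\|u\|_{L^6}^6 .
\]

\subsection*{Previous results}
On the standard torus, Herr, Tataru and Tzvetkov \cite{HTT} proved small-data global well-posedness in their space $X^1$. Ionescu and Pausader \cite{IP} treated large data, using the Euclidean theorem of Colliander, Keel, Staffilani, Takaoka and Tao \cite{CKSTT}. Strunk \cite{S2} extended large-data global well-posedness to all rectangular three-tori. Kwak \cite{K} has since treated rectangular tori of every dimension $d\ge3$, and Chen and Wang \cite{CW} the focusing equation on the standard three-torus below the ground state. The scale-invariant Strichartz estimates of Killip and Vi\c san \cite{KV} are also proved for rectangular tori.

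These theories give the bound $\|u(t)\|_{H^s}\le Ce^{C|t|}\|u_0\|_{H^s}$ for $s>1$. Bourgain's method for polynomial bounds \cite{B96} needs a subcritical nonlinearity. The best result for \eqref{nls} is due to Deng \cite{D}: on almost every rectangular torus, and for \emph{small} energy,
\[
 \|u(t)\|_{H^s}\ls \|u_0\|_{H^s}+|t|^{300(s-1)}.
\]
Deng asks whether polynomial growth holds for large energy, and notes that his argument fails completely on rational tori. Zhu \cite{Z} has recently proved a four-dimensional analogue, again for small energy and almost every rectangular torus.

\subsection*{The result}
We call $A$ \emph{Diophantine of exponent $\kappa>0$} if, for some $c>0$,
\begin{equation}\label{dio}
 \dist(\tau A,\Z^{3\times3})\ge c\,\tau^{-\kappa}\qquad\text{for all real }\tau\ge1.
\end{equation}
This holds for some $\kappa$ as soon as one ratio $A_{ij}/A_{11}$ is irrational and not a Liouville number. If it fails for every $\kappa$, then the vector $(A_{ij}/A_{11})$ is approximable by rational vectors to every order. Such vectors form a set of Hausdorff dimension zero.

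\begin{theorem}\label{main}
Let $A$ be any positive definite symmetric matrix, let $E\ge1$, and let $u_0\in H^1(\T^3)$ satisfy $\cE(u_0)\le E$.
\begin{enumerate}
\item[(a)] Equation \eqref{nls} has a unique global solution $u\in C(\R;H^1)\cap X^1_{\rm loc}$. Mass and energy are conserved, and the solution map is continuous from $H^1$ to $X^1([-T,T])$ for every $T$. On every unit interval $I$ we have $\|u\|_{X^1(I)}\le C(A,E)$.
\item[(b)] If $u_0\in H^s$ with $s>1$, then, with $C=C(A,E,s)$,
\[
 \|u(t)\|_{H^s}\le C\,(1+\|u_0\|_{H^s})\exp\bigl(C|t|^{4/7}\bigr)\qquad(t\in\R).
\]
\item[(c)] Suppose that $A$ satisfies \eqref{dio}. There is $a=a(\kappa)$ such that
\begin{equation}\label{long}
 \|P_{>N}u\|_{L^{10}([-T,T]\times\T^3)}\le C(A,E)\qquad(T\ge2,\ N\ge T^a).
\end{equation}
If moreover $u_0\in H^s$ with $s>1$, then
\[
 \|u(t)\|_{H^s}\le C(A,E,s)\bigl(\|u_0\|_{H^s}+(1+|t|)^{a(s-1)}\bigr)\qquad(t\in\R).
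\]
\end{enumerate}
\end{theorem}

Part (a) contains the main theorem of \cite{S2} and removes the assumption that the torus is rectangular. Part (b) needs neither an arithmetic condition nor smallness. To my knowledge it is the first improvement on the exponential bound for the standard torus, even at small energy. Part (c) answers Deng's question, for an explicit class of tori that need not be rectangular. We have not optimized $a$, and our value is larger than Deng's small-energy exponent. We do not decide whether growth on rational tori is polynomial.

\subsection*{Method}
For (a) we compare concentrating solutions with Euclidean ones, as in \cite{IP}, and we use weak limits, as in \cite{K}. We show that each concentration of the nonlinear solution is already visible in the initial data. Bessel's inequality then bounds the number of concentrations, so no induction on energy is needed.

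For (c) we prove a long-time bound on high frequencies, as Deng does. Smallness is avoided by finding, in each unit time interval, a short subinterval on which the solution is small. Everything that happened before this subinterval has dispersed by its end.

For (b) we use mass and energy together. It is an idea of \cite{CKSTT} that conservation of mass obstructs a clean transfer of energy to high frequencies. We express this as a nonlocal Hamilton--Jacobi inequality, \eqref{HJ} below, for the energy above frequency $e^x$. The inequality is superlinear, and a comparison argument shows that in time $T$ energy travels only a distance $O(T^{4/7})$ in $x$.

Apart from standard harmonic analysis, we use only the Euclidean theorem and the basic properties of the spaces $X^s$ and $Y^s$. Both are stated below.

\subsection*{Notation}
Fix a smooth radial $\chi\colon\R^3\to[0,1]$ that equals $1$ for $|\xi|\le1$ and $0$ for $|\xi|\ge2$. For dyadic $N\ge1$, the operator $P_{\le N}$ has symbol $\chi(\xi/N)$. We set $P_{>N}=1-P_{\le N}$, $P_1=P_{\le1}$, and $P_N=P_{\le N}-P_{\le N/2}$ for $N\ge2$. We write $\la g,h\ra=\int g\bar h\,dx$ and $L^pL^q=L^p_tL^q_x$. The letters $I,J$ denote compact time intervals of length at most $2$. All constants may depend on $A$.

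\section{Linear estimates}

For $\varphi\in C_c^\infty(\R^3)$ let
\[
 \cK_N^\varphi(t,x)=\sum_{\xi\in\Z^3}\varphi(\xi/N)e^{i(x\cdot\xi-tQ(\xi))}.
\]
For non-diagonal $A$ this kernel does not factor into one-dimensional sums. We estimate it through a symplectic lattice, an approach that comes from work on values of quadratic forms \cite{G,BGHM}. The case we need has a short direct proof.

\begin{lemma}\label{kernel}
With constants depending on $\varphi$, the following hold.
\begin{enumerate}
\item[(i)] $\|\cK_N^\varphi\|_{L^r([-2,2];L^\infty)}\ls_r N^{3-2/r}$ for $r>4/3$.
\item[(ii)] $|\cK_N^\varphi(t,x)|\ls N^3\bigl(N^{-1}+(N^2|t|)^{-1}+|t|\bigr)^{3/2}$.
\item[(iii)] If \eqref{dio} holds and $\beta=\frac1{13(1+\kappa)}$, then $|\cK_N^\varphi(t,x)|\ls N^{3-\beta}$ for $N^{-1}\le|t|\le N^\beta$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that $N$ is large. Let $B=A/\pi$, and give $\R^3\times\R^3$ the norm
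\[
 \|(m,n)\|_t=\max(|m|,\,N^2|tBm-n|).
\]
Let $\cR(t)$ be the number of $z\in\Z^6$ with $\|z\|_t\le N/4$. Weyl differencing and Poisson summation give
\begin{equation}\label{weyl}
 |\cK_N^\varphi(t,x)|^2\ls N^3\sum_{|m|\ls N}\sum_{n\in\Z^3}(1+N|tBm-n|)^{-10}\ls N^3\cR(t).
\end{equation}
For the last step, cover the region $|m|\ls N$, $N|tBm-n|\le2^j$ by $O(2^{3j})$ balls of radius $N/8$. Each ball contains at most $\cR(t)$ lattice points.

For lattice points $z=(m,n)$ and $z'=(m',n')$, the symplectic form $\omega(z,z')=m\cdot n'-m'\cdot n$ is an integer. Since $B$ is symmetric,
\begin{equation}\label{symp}
 \omega(z,z')=(t'-t)\,m\cdot Bm'-m\cdot(t'Bm'-n')+m'\cdot(tBm-n).
\end{equation}
Taking $t'=t$, we see that $\omega$ vanishes on pairs of points counted by $\cR(t)$. These points therefore lie in a subspace of dimension at most $3$. They are $h(t)$-separated, where
\[
 h(t)=\min\Bigl(N,\min_{z\in\Z^6\setminus0}\|z\|_t\Bigr)\ge1.
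\]
Comparing volumes in that subspace gives $\cR(t)\ls(N/h(t))^3$. Hence
\begin{equation}\label{height}
 |\cK_N^\varphi(t,x)|\ls N^3h(t)^{-3/2}.
\end{equation}

(i) By \eqref{height} and dyadic summation, it suffices to prove
\begin{equation}\label{meas}
 |\{t\in[-2,2]:h(t)\le H\}|\ls H^2N^{-2}\qquad(H\ge1).
\end{equation}
We may assume $H\le N/4$. For each $t$ in this set choose $z=(m,n)\neq0$ with $\|z\|_t\le H$. Then $m\ne0$. Fix a dyadic $M\le H$ and an interval of length $cM^{-2}$, with $c$ small. Consider the times in this interval for which $M\le|m|<2M$.

For two such times, \eqref{symp} gives $|\omega(z,z')|<1$, so $\omega(z,z')=0$. Using \eqref{symp} again,
\[
 |t-t'|\,|m\cdot Bm'|\le4MHN^{-2}.
\]
If $|t-t'|\ge CH/(MN^2)$ with $C$ large, it follows that
$|m\cdot Bm'|\le\frac14(m\cdot Bm)^{1/2}(m'\cdot Bm')^{1/2}$.
Four nonzero vectors in $\R^3$ cannot satisfy this pairwise, because their Gram matrix would be invertible. So the times under consideration are covered by three intervals of length $2CH/(MN^2)$. Summing over the $O(M^2)$ intervals and then over $M\le H$ proves \eqref{meas}.

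(ii) Let $z=(m,n)\ne0$. If $n=0$, then $\|z\|_t\gs N^2|t|$. If $n\ne0$, then either $\|z\|_t\ge N^2/2$, or $|tBm|\ge1/2$ and so $|m|\gs1/|t|$. Now use \eqref{height}.

(iii) Put $H=N^{2\beta}$. By \eqref{weyl} it suffices to rule out $\cR(t)\ge N^3/H$. Suppose that this holds, and fix $i,j$. For the points counted by $\cR(t)$, the vector $m$ determines $n$. Some line parallel to the $j$th axis therefore contains $\gs N/H$ of the vectors $m$. Taking differences, we find $\gs N/H$ integer pairs $(k,l)$ with
\[
 |k|\le N/2,\qquad |tB_{ij}k-l|\le1/(2N).
\]
The determinant of two such pairs is at most $1/2$ in modulus, and hence is zero. So all the pairs are multiples of one primitive pair, and one of the multipliers has modulus $\gs N/H$. This gives an integer $1\le q_{ij}\ls H$ with $\dist(q_{ij}tB_{ij},\Z)\ls HN^{-2}$.

Let $\tau=\pi^{-1}|t|\prod_{i\le j}q_{ij}$. Then
\[
 N^{-1}\ls\tau\ls N^{13\beta},\qquad \dist(\tau A,\Z^{3\times3})\ls N^{12\beta-2}.
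\]
On the other hand, \eqref{dio} implies $\dist(\tau A,\Z^{3\times3})\gs\min(\tau,\tau^{-\kappa})\gs N^{-1}$. (For $\tau<1$, apply it to an integer multiple of $\tau$ in $[1,2]$.) Since $12\beta<1$, this is a contradiction for large $N$.
\end{proof}

\subsection*{Function spaces}
For a right-continuous function $b$ on $I$, let
\[
 \|b\|_{V^2(I)}=\sup_I|b|+\sup_{t_0<\dots<t_k}\Bigl(\sum_j|b(t_j)-b(t_{j-1})|^2\Bigr)^{1/2},
\]
and put
\[
 \|g\|_{Y^s(I)}^2=\sum_\xi\la\xi\ra^{2s}\|e^{itQ(\xi)}\hat g(t,\xi)\|_{V^2(I)}^2 .
\]
The space $X^s$ is defined in the same way, with the atomic space $U^2$ in place of $V^2$. Let $\cI F(t)=\int_{t_0}^te^{i(t-t')\Delta}F(t')\,dt'$, where $t_0\in I$. We use the following facts from \cite{HHK} and \cite[Section 2]{HTT}. They are statements about $e^{-it\Delta}g$, so they do not depend on $A$.
\begin{itemize}
\item $X^s\subset Y^s\subset L^\infty H^s$, and $\|e^{it\Delta}\phi\|_{X^s}\ls\|\phi\|_{H^s}$.
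\item For $p>2$ we have $Y^0\subset U^p_\Delta L^2$. Thus an $L^pL^q$ estimate for free solutions with $L^2$ data extends to $Y^0$.
\item For $s\ge0$,
\begin{equation}\label{dual}
 \|\cI F\|_{X^s(I)}\ls\sup\Bigl\{\Bigl|\int_I\la F,g\ra\,dt\Bigr|:\|g\|_{Y^{-s}(I)}\le1\Bigr\}.
\end{equation}
This holds for $F\in L^1H^s$, and we apply it to rougher $F$ by truncating in frequency.
\end{itemize}

\begin{lemma}\label{str}
Let $2<q\le\infty$ and $\frac8p+\frac6q<3$. If the spatial frequencies of $g$ lie in a cube of side $O(N)$, then
\[
 \|g\|_{L^pL^q(I)}\ls N^{\frac32-\frac2p-\frac3q}\|g\|_{Y^0(I)}.
\]
\end{lemma}

\begin{proof}
Let $q=\infty$, so that $p>8/3$. For free solutions the estimate follows from $TT^*$, Young's inequality and Lemma~\ref{kernel}(i) with $r=p/2$. The position of the cube is irrelevant by Galilean invariance. The estimate extends to $Y^0$. H\"older's inequality with the $L^\infty L^2$ bound gives the other exponents.
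\end{proof}

On rectangular tori the case $q=4$ is due to Bourgain \cite{B07}. Define
\[
 z_N(g;I)=N^{7/12}\|P_Ng\|_{L^6L^4(I)},\qquad \|g\|_{Z(I)}^6=\sum_Nz_N(g;I)^6 .
\]
The quantity $\|g\|_{Z(I)}^6$ is an integral over $I$, so it can be made small by subdividing $I$. Lemma~\ref{str} gives $z_N(g;I)\ls\|P_Ng\|_{Y^1(I)}$. Using the lemma with $(p,q)=\frac{19}{20}(6,4)$, together with H\"older's inequality, we get
\begin{equation}\label{interp}
 z_N(g;I)\ls\|P_Ng\|_{Y^1(I)}^{19/20}\bigl(N^{-1/2}\|P_Ng\|_{L^\infty(I\times\T^3)}\bigr)^{1/20}.
\end{equation}
The Besov embedding $B^{7/12}_{4,6}\subset L^{18}$ gives
\begin{equation}\label{L10}
 \|g\|_{L^{10}_{t,x}}^{10}\le\|g\|_{L^6L^{18}}^6\|g\|_{L^\infty L^6}^4\ls\|g\|_Z^6\|g\|_{L^\infty H^1}^4 .
\end{equation}

\section{Multilinear estimates and local theory}

Fix a Schwartz function $\vartheta$ on $\R$ with integral $1$ and Fourier support in $[-1,1]$. Extend $g\in Y^0(I)$ by zero, and define its low-modulation part by
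\[
 g^\Lambda(t)=\int_\R\Lambda\vartheta(\Lambda\tau)e^{i\tau\Delta}g(t-\tau)\,d\tau .
\]
Its space-time Fourier transform is supported where $|\tau+Q(\xi)|\le\Lambda$. By Minkowski's inequality, $g^\Lambda$ obeys the $L^\infty L^2$ bound and the bounds of Lemma~\ref{str} on all of $\R$. For $b$ extended by zero we have $\|b-b(\cdot-\tau)\|_{L^2(\R)}^2\ls|\tau|\|b\|_{V^2}^2$. Therefore
\begin{equation}\label{mod}
 \|g-g^\Lambda\|_{L^2(\R\times\T^3)}\ls\Lambda^{-1/2}\|g\|_{Y^0(I)}.
\end{equation}

Part (i) of the next lemma follows the cube decomposition of \cite{HTT}, with mixed norms as in \cite{S1}.

\begin{lemma}\label{six}
Let $g_0,\dots,g_5\in Y^0(I)$. Suppose that for $2\le j\le5$ the function $g_j$ has frequencies $|\xi|\ls N_j$, where $N_2\ge\dots\ge N_5\ge1$. Let $\tilde g_j$ be $g_j$ or $\bar g_j$, and put
\[
 \mathcal S=\iint\prod_{j=0}^5\tilde g_j\,dx\,dt,\qquad
 \mathcal Y=\|g_0\|_{Y^0}\|g_1\|_{Y^0}\prod_{j=2}^5N_j\|g_j\|_{Y^0}.
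\]
\begin{enumerate}
\item[(i)] We have
\[
 |\mathcal S|\ls\Bigl(\frac{N_5}{N_2}\Bigr)^{1/6}\|g_0\|_{Y^0}\|g_1\|_{Y^0}\prod_{j=2}^5N_j^{7/12}\|g_j\|_{L^6L^4}\ls\Bigl(\frac{N_5}{N_2}\Bigr)^{1/6}\mathcal Y.
\]
\item[(ii)] Replacing every $g_j$ by $g_j^\Lambda$ changes $\mathcal S$ by $O(N_2\Lambda^{-1/2}\mathcal Y)$.
\item[(iii)] Suppose that both or neither of $g_0,g_1$ are conjugated, and that one of them has frequencies $|\xi|\gs N$. Then $|\mathcal S|\ls(N_2/N)\mathcal Y$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Split $g_0$ into pieces with frequencies in cubes of side $N_2$. Their products with $\tilde g_2\tilde g_4$ are almost orthogonal. Estimate the three factors in $L^6L^4$, $L^6L^4$ and $L^6L^\infty$, and use Bernstein's inequality on the last. This gives
\[
 \|\tilde g_0\tilde g_2\tilde g_4\|_{L^2_{t,x}}\ls N_2^{5/12}N_4^{3/4}\|g_0\|_{Y^0}\|g_2\|_{L^6L^4}\|g_4\|_{L^6L^4}.
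\]
Here $N_2^{5/12}N_4^{3/4}=(N_4/N_2)^{1/6}(N_2N_4)^{7/12}$. Treat $\tilde g_1\tilde g_3\tilde g_5$ in the same way, apply Cauchy--Schwarz, and use $N_4\le N_3$.

(ii) The difference is a sum of six terms, each containing one factor $g_j-g_j^\Lambda$. If $j\le1$, put this factor in $L^2L^2$, the other factor with index at most $1$ in $L^\infty L^2$, and the remaining four in $L^8L^\infty$. If $j\ge2$, put this factor in $L^2L^\infty$, the first two in $L^\infty L^2$, and the remaining three in $L^6L^\infty$. By \eqref{mod}, Bernstein's inequality and Lemma~\ref{str}, the respective bounds are $\Lambda^{-1/2}(N_2^{1/4})^4\mathcal Y$ and $\Lambda^{-1/2}N_2^{1/2}(N_2^{1/6})^3\mathcal Y$.

(iii) By (i) we may assume $N_2\ll N$. Take $\Lambda=cN^2$ in (ii), with $c$ small. The low-modulation integral vanishes, because $Q(\xi_0)+Q(\xi_1)+O(N_2^2+\Lambda)$ cannot be zero.
\end{proof}

\subsection*{Local theory}
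Decompose five functions $u_j$ dyadically and order the frequencies as $N_1\ge\dots\ge N_5$. The product has frequency $N\ls N_1$. Apply \eqref{dual} and Lemma~\ref{six}(i). The sum over $N,N_1$ is handled by Schur's test with the factor $N/N_1$. The sum over $N_2,\dots,N_5$ is handled by H\"older's inequality in $\ell^4$ with the factor $(N_5/N_2)^{1/6}$. Since $\sum_Nz_N(u)^4\ls\|u\|_{Y^1}\|u\|_Z^3$, we obtain
\begin{equation}\label{quintic}
 \|\cI(\tilde u_1\cdots\tilde u_5)\|_{X^1}\ls\sum_i\|u_i\|_{Y^1}\prod_{j\ne i}\|u_j\|_{Y^1}^{1/4}\|u_j\|_Z^{3/4}.
\end{equation}

By a \emph{solution} on $I$ we mean a function in $C(I;H^1)\cap Y^1(I)$ that satisfies Duhamel's formula. By \eqref{quintic} it belongs to $X^1(I)$.

Let $\|u_0\|_{H^1}\le R$, let $\eta$ be small in terms of $R$, and choose $I\ni0$ with $\|e^{it\Delta}u_0\|_{Z(I)}\le\eta$. By \eqref{quintic}, the Duhamel map is a contraction on $\{\|u\|_{Y^1}\le2R,\ \|u\|_Z\le2\eta\}$. This gives local existence. Uniqueness and locally Lipschitz dependence in $X^1$ follow from \eqref{quintic} after subdividing into intervals of small $Z$ norm.

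\begin{lemma}\label{persist}
Let $W\colon[0,\infty)\to[0,\infty)$ be continuous and nondecreasing, with $W(2r)\le C_WW(r)$. If $u$ is a solution with $\|u\|_{Y^1(I)}\le R$, then for every $t_0\in I$,
\[
 \sum_\xi W(\la\xi\ra)\|e^{itQ(\xi)}\hat u(t,\xi)\|_{V^2(I)}^2\ls_{R,C_W}\sum_\xi W(\la\xi\ra)|\hat u(t_0,\xi)|^2 .
\]
\end{lemma}

\begin{proof}
Call the left side $\|u\|_W^2$. Replacing $W$ by $\min(W,k)$ and letting $k\to\infty$, we may assume that $W$ is bounded.

Let $\Pi_\lambda$ be the projection onto $\la\xi\ra\ge\lambda$. Expand $f(u)$ dyadically. In any term that contributes to $\Pi_\lambda f(u)$, a factor of highest frequency is unchanged by $\Pi_{c\lambda}$. Fix the other four frequencies and sum over the frequency of this factor. The result is a bounded Fourier multiplier applied to $\Pi_{c\lambda}u$, and we use it as $g_1$ in Lemma~\ref{six}(i). With \eqref{dual} this gives
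\[
 \|\Pi_\lambda\cI f(u)\|_{Y^0}\ls R\|u\|_Z^3\|\Pi_{c\lambda}u\|_{Y^0}\qquad(\lambda\ge0).
\]
Square this and integrate against $W(0)\delta_0+dW(\lambda)$. The doubling condition gives $\|\cI f(u)\|_W\ls_{C_W}R\|u\|_Z^3\|u\|_W$. On intervals of small $Z$ norm this term can be absorbed, and $O_{R,C_W}(1)$ such intervals cover $I$.
\end{proof}

In particular $H^s$ regularity persists, and $\|u\|_{Y^s(I)}\ls_{R,s}\|u(t_0)\|_{H^s}$. Approximation by smooth data shows that mass and energy are conserved.

If $\cE(u)\le E$, then \eqref{quintic} gives $\|u\|_{Y^1}\le\sqrt{2E}+C\|u\|_{Y^1}^2\|u\|_Z^3$. By a continuity argument, there is $\eta_E>0$ such that
\begin{equation}\label{ZY}
 \|u\|_{Z(I)}\le\eta_E\quad\Longrightarrow\quad\|u\|_{Y^1(I)}\le2\sqrt{2E}.
\end{equation}
Suppose that the $Z$ norm stays bounded up to a finite time $T^*$. Then so does the $Y^1$ norm. Each Fourier coefficient has a limit at $T^*$, so $u(t)$ has a limit in $H^1$ by dominated convergence. The solution therefore continues past $T^*$.

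\section{Pointwise bounds for the Duhamel term}

Let $\cN(g_1,\dots,g_5)$ be the product $g_1\bar g_2g_3\bar g_4g_5$ minus three terms: for each $j\in\{1,3,5\}$ we subtract $g_j$ times the spatial mean of the product of the other four factors. Thus
\[
 \cN(u):=\cN(u,\dots,u)=f(u)-3\mu u,\qquad\mu(t)=(2\pi)^{-3}\int|u(t)|^4dx.
\]
Each subtracted term is an average of products in which four of the factors are translated in space. All our norms are translation invariant, so Lemma~\ref{six} and H\"older's inequality apply to $\cN$ as they do to a product.

In this section $u$ is any function with $\|u\|_{Y^1(I)}\le R$, and constants may depend on $R$. For dyadic $\mathbf M=(M_1,\dots,M_5)$ put $\cN_{\mathbf M}=\cN(P_{M_1}u,\dots,P_{M_5}u)$. Given a dyadic $N$, let
\[
 \rho=\frac{\min(N,M_1,\dots,M_5)}{\max(N,M_1,\dots,M_5)}.
\]
Note that $\sum_{\mathbf M}\rho^c\ls_c1$ for every $c>0$.

\begin{lemma}\label{test}
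Let $\varphi\in C_c^\infty(\R^3)$, and suppose that $\varphi$ vanishes near $0$ or that $N=1$. Let $\psi(t,x)=N^{-1/2}\cK_N^\varphi(t-t_0,x-x_0)$, with any $t_0\in\R$ and $x_0\in\T^3$. Then
\begin{equation}\label{test1}
 \Bigl|\int_I\la\cN_{\mathbf M},\psi\ra\,dt\Bigr|\ls_\varphi\rho^{1/80}.
\end{equation}
If $|\cK_N^\varphi(t-t_0,x)|\le\delta N^3$ on $I\times\T^3$, then, with $c_0=1/1200$,
\begin{equation}\label{test2}
 \Bigl|\int_I\la\cN(u),\psi\ra\,dt\Bigr|\ls_\varphi\delta^{c_0}.
\end{equation}
\end{lemma}

\begin{proof}
Let $N_1\ge\dots\ge N_5$ be the decreasing rearrangement of $\mathbf M$. The integral in \eqref{test1} vanishes unless $N\ls N_1\ls\max(N,N_2)$. Since $\|\psi\|_{Y^0}\ls N$, Lemma~\ref{six}(i) bounds it by
\begin{equation}\label{first}
 C\,\frac N{N_1}\Bigl(\frac{N_5}{N_2}\Bigr)^{1/6}.
\end{equation}
If $N_2\gs N$, then $N_1\sim N_2$ and \eqref{first} is $O(\rho^{1/6})$.

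Now assume $M:=N_2\ll N\sim N_1$. We claim that the integral is also bounded by
\begin{equation}\label{second}
 C(M/N)^{1/4}(M/N_5)^{3/2}.
\end{equation}
The geometric mean of \eqref{first} and \eqref{second}, with weights $\frac{19}{20}$ and $\frac1{20}$, is at most a constant times $(N_5/M)^{1/12}(M/N)^{1/80}$. So the claim implies \eqref{test1}.

Write $g=P_{N_1}u$. Any spatial mean containing $g$ vanishes. If $g$ is conjugated in $\cN_{\mathbf M}$, then \eqref{second} follows from Lemma~\ref{six}(iii), since $\psi$ is also conjugated.

Otherwise $\cN_{\mathbf M}=g\,(V-\operatorname{mean}V)$, where $V$ is the product of the four low-frequency factors. Apply Lemma~\ref{six}(ii) with $\Lambda=M^2(N/M)^{1/2}$. The error is $O((M/N)^{1/4})$. Let $V'$ be the product of the low-modulation parts of the four factors. By Lemma~\ref{str} with $(p,q)=(4,8)$,
\[
 \|V'\|_{L^1L^2(\R)}\ls(N_2N_3N_4N_5)^{-3/8}\le N_5^{-3/2}.
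\]
In the low-modulation integral, let $\xi$ be the frequency of $\psi^\Lambda$ and $k$ that of $V'$. Then $0<|k|\ls M$, since the mean has been removed. Integration in time forces $|Q(\xi)-Q(\xi-k)|\ls\Lambda$, and so $|\xi\cdot Ak|\ls\Lambda$. For fixed $k$ there are $O(N^2\Lambda/|k|)$ such $\xi$ with $|\xi|\ls N$. Every Fourier coefficient of $\psi^\Lambda$ is $O(N^{-1/2})$, and $\|g^\Lambda\|_{L^\infty L^2}\ls N^{-1}$. By Cauchy--Schwarz in $\xi$ and then in $k$, the integral is
\[
 \ls\Bigl(\frac\Lambda N\Bigr)^{1/2}\int_\R\sum_{0<|k|\ls M}\frac{|\widehat{V'}(t,k)|}{|k|^{1/2}}\,dt
 \ls\Bigl(\frac\Lambda N\Bigr)^{1/2}MN_5^{-3/2}.
\]
This is \eqref{second}.

For \eqref{test2}, we have $\|\psi\|_{L^\infty_{t,x}}\le\delta N^{5/2}$, and $\|\psi\|_{L^5_{t,x}}\ls N^{3/2}$ by Lemma~\ref{str}. Hence $\|\psi\|_{L^6_{t,x}}\ls\delta^{1/6}N^{5/3}$. Also $\|P_{M_j}u\|_{L^6_{t,x}}\ls M_j^{-1/3}$. By H\"older's inequality, the integral in \eqref{test1} is $O(\delta^{1/6}\rho^{-5/3})$. Take the geometric mean with \eqref{test1}, giving this bound the weight $1/200$. A positive power of $\rho$ remains, so we can sum over $\mathbf M$.
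\end{proof}

\begin{cor}\label{duh}
Let $\cJ_I(t)=\int_{I\cap(-\infty,t]}e^{i(t-t')\Delta}\cN(u)(t')\,dt'$ and $\nu=1/3200$. For every $J$ and $N$,
\begin{equation}\label{near}
 z_N(\cJ_I;J)\ls\sup_M\ \min(M/N,N/M)^\nu\,z_M(u;I)^2 .
\end{equation}
If \eqref{dio} holds and $N^{-1}\le|t-t'|\le N^\beta$ for all $t\in J$ and $t'\in I$, then
\begin{equation}\label{far}
 z_N(\cJ_I;J)\ls N^{-\beta c_0/20}.
\end{equation}
\end{cor}

\begin{proof}
Let $\cJ_{\mathbf M}$ be the contribution of $\cN_{\mathbf M}$. By \eqref{dual} and Lemma~\ref{six}(i),
\[
 \|P_N\cJ_{\mathbf M}\|_{Y^1(J)}\ls\max_jz_{M_j}(u;I)^4.
\]
Up to a constant factor, $N^{-1/2}P_N\cJ_{\mathbf M}(t_0,x_0)$ is the integral in \eqref{test1}, taken over $I\cap(-\infty,t_0]$. Since $z_M(u;I)\ls1$, inequality \eqref{interp} gives
\[
 z_N(\cJ_{\mathbf M};J)\ls\rho^{2\nu}\max_jz_{M_j}(u;I)^2 .
\]
We have $\rho\le\min(M_j/N,N/M_j)$ for each $j$, so summing over $\mathbf M$ proves \eqref{near}. For \eqref{far}, use \eqref{interp}, \eqref{quintic}, \eqref{test2} and Lemma~\ref{kernel}(iii).
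\end{proof}

\section{Global well-posedness}

We use the following result on $\R^3$. It holds for $\Delta=\nabla\cdot A\nabla$ by a linear change of variables. Homogeneous Sobolev norms are defined with the weight $Q(\xi)^{1/2}$.

\begin{theorem}[{\cite{CKSTT}}]\label{eucl}
For data in $\dot H^1(\R^3)$ of energy at most $E$, the equation $i\partial_tU+\Delta U=f(U)$ has a global solution $U\in C(\R;\dot H^1)$, with conserved energy and $\|U\|_{L^{10}(\R\times\R^3)}\le C(E)$. The limits of $e^{-it\Delta}U(t)$ as $t\to\pm\infty$ exist in $\dot H^1$.
\end{theorem}

We also use the standard small-data bound: $\|U\|_{L^{10}_{t,x}}\ls\|U(t)\|_{\dot H^1}$ whenever the right side is small at some time $t$.

By Section 3, Theorem~\ref{main}(a) follows from the next proposition.

\begin{prop}\label{short}
For every $E$ there are $\tau>0$ and $C$ such that $\|u\|_{Z(I)}\le C$ for every solution with $\cE(u)\le E$ on an interval of length $|I|\le\tau$.
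\end{prop}

\begin{proof}
In this proof $c$ and $C$ depend only on $A$ and $E$. Suppose the proposition fails, and fix any integer $\ell$. Then there are solutions $u_n$ on $[0,\tau_n]$, with $\cE(u_n)\le E$ and $\tau_n\to0$, such that $[0,\tau_n]$ splits into consecutive intervals $I_n^1,\dots,I_n^\ell$ with $\|u_n\|_{Z(I_n^k)}=\eta_E$. By \eqref{ZY}, $\|u_n\|_{Y^1([0,\tau_n])}\le C\ell$. We will prove $\ell\le C$, which is a contradiction. We pass to subsequences freely.

\emph{Step 1: each interval contains a concentration.}
By \eqref{ZY} we have $\sum_Nz_N(u_n;I_n^k)^2\le C$. So $z_N(u_n;I_n^k)\ge c$ for some $N=N_n^k$. Bernstein's inequality gives $z_N(u_n;I_n^k)\le C(N^2|I_n^k|)^{1/6}$. Hence $|I_n^k|\ge cN^{-2}$, and $N_n^k\to\infty$. By \eqref{interp} there is $(t_n^k,x_n^k)\in I_n^k\times\T^3$ with
\[
 |P_Nu_n(t_n^k,x_n^k)|\ge cN^{1/2}.
\]
The equation bounds $\partial_tu_n$ in $H^{-1}$, so $|\partial_tP_Nu_n|\le CN^{5/2}$. The lower bound therefore persists on a subinterval of $I_n^k$ that has length $cN^{-2}$ and contains $t_n^k$.

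Let $\mathcal B_n^k$ be the product of this subinterval and the ball of radius $C/N$ about $x_n^k$. Since $\|u_n(t)\|_{L^6}\le C$, the part of the kernel of $P_N$ outside the ball is negligible when the radius constant is large. Cauchy--Schwarz on the ball gives
\begin{equation}\label{box}
 \iint_{\mathcal B_n^k}|u_n|^2\ge c(N_n^k)^{-4},\qquad|\mathcal B_n^k|\le C(N_n^k)^{-5}.
\end{equation}
We may assume that for each pair $k,l$ the quantity
\begin{equation}\label{frames}
 |\log(N_n^k/N_n^l)|+(N_n^k)^2|t_n^k-t_n^l|+N_n^k\dist(x_n^k,x_n^l)
\end{equation}
is bounded or tends to infinity. Boundedness defines an equivalence relation on $\{1,\dots,\ell\}$.

\emph{Step 2: each class has at most $C$ elements.}
Choose a representative $(N_n,t_n,x_n)$ of a class. We may assume that $N_n^2t_n$ is bounded or tends to infinity. In the first case replace $t_n$ by $0$, which does not affect whether \eqref{frames} is bounded. Regard $u_n$ as a periodic function on $\R^3$, and put
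\[
 U_n(t,x)=N_n^{-1/2}u_n(t_n+N_n^{-2}t,\,x_n+N_n^{-1}x).
\]
The rescaled time intervals converge to an interval $I_\infty$. It has the form $[0,b)$ with $b>0$ in the first case, and $(-\infty,b)$ with $b\ge0$ in the second.

The functions $U_n$ are bounded in $L^\infty H^1_{\rm loc}$, and $\partial_tU_n$ in $L^\infty H^{-1}_{\rm loc}$. By the Rellich and Arzel\`a--Ascoli theorems, $U_n\to U$ in $L^2_{\rm loc}(\R^3)$, locally uniformly on $I_\infty$. The $L^6$ bound gives convergence in $L^5_{\rm loc}$ too, so $U$ solves the Euclidean equation in distributions. By lower semicontinuity and \eqref{L10}, $U(t)$ has energy at most $E$, and $U\in L^{10}(I_\infty\times\R^3)$.

Let $U'$ be the solution from Theorem~\ref{eucl} that agrees with $U$ at one time. The difference $U-U'$ solves the linear equation with zero data and forcing $f(U)-f(U')\in L^2_{t,x}$. By the Euclidean Strichartz estimates it lies in $L^{10/3}_{t,x}$ locally in time, and
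\[
 \|U-U'\|_{L^{10/3}_{t,x}}\ls\bigl(\|U\|_{L^{10}_{t,x}}^4+\|U'\|_{L^{10}_{t,x}}^4\bigr)\|U-U'\|_{L^{10/3}_{t,x}}.
\]
Applying this on successive short intervals gives $U=U'$. In particular $\|U\|_{L^{10}_{t,x}}\le C$, independently of $\ell$.

For $k$ in the class, the rescaled boxes $\mathcal B_n^k$ converge to nondegenerate boxes with disjoint interiors. The bounds \eqref{box} pass to the limit. (Times near $b$ cause no loss, since the local $L^2$ norms are uniformly bounded.) By H\"older's inequality, $\iint|U|^{10}\ge c$ on each limiting box. So the class has at most $C$ elements.

\emph{Step 3: each class is visible at time zero.}
Since $\|U\|_{L^{10}_{t,x}}\ge c$, the small-data bound gives $\|U(t)\|_{\dot H^1}\ge c$ for all $t$. Let $\Phi=U(0)$ in the first case, and $\Phi=\lim_{t\to-\infty}e^{-it\Delta}U(t)$ in the second. Choose $g$ with
\[
 \hat g\in C_c^\infty(\R^3\setminus0),\qquad\|g\|_{\dot H^{-1}}=1,\qquad|\la\Phi,g\ra|\ge c.
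\]
Define the periodic free solution
\begin{equation}\label{poisson}
 \psi_n(t,x)=\sum_{y\in2\pi\Z^3}N_n^{5/2}\bigl(e^{iN_n^2(t-t_n)\Delta}g\bigr)\bigl(N_n(x-x_n+y)\bigr).
\end{equation}
By Poisson summation, $\psi_n=N_n^{-1/2}\cK_{N_n}^\varphi(t-t_n,x-x_n)$, where $\varphi$ is a constant multiple of $\hat g$. Riemann sums show that $\|\psi_n(0)\|_{H^{-1}}\to1$.

Fix $t\in I_\infty$. The $L^2$ norms of $U_n(t)$ on unit cubes are uniformly bounded, and $e^{it\Delta}g$ is a Schwartz function. Hence
\begin{equation}\label{pair}
 \la u_n,\psi_n\ra(t_n+N_n^{-2}t)=\la U_n(t),e^{it\Delta}g\ra_{\R^3}\longrightarrow\la e^{-it\Delta}U(t),g\ra_{\R^3}.
\end{equation}
We claim that
\begin{equation}\label{visible}
 \la u_n(0),\psi_n(0)\ra\longrightarrow\la\Phi,g\ra .
\end{equation}
In the first case this is \eqref{pair} with $t=0$. In the second case, fix $T>1$ and integrate
\[
 i\frac d{dt}\la u_n,\psi_n\ra=\la\cN(u_n),\psi_n\ra+3\mu_n\la u_n,\psi_n\ra
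\]
over $[0,t_n-TN_n^{-2}]$. The last term contributes $O(\tau_n)$. By Lemma~\ref{kernel}(ii) and \eqref{test2}, the first term contributes
\[
 O_{\ell,g}\bigl((N_n^{-1}+T^{-1}+\tau_n)^{3c_0/2}\bigr).
\]
Let $n\to\infty$, using \eqref{pair} with $t=-T$, and then let $T\to\infty$. This proves \eqref{visible}.

\emph{Step 4: there are at most $C$ classes.}
Let $\psi_n$ and $\psi_n'$ come from different classes. We show that the $H^{-1}$ inner product of $\psi_n(0)$ and $\psi_n'(0)$ tends to zero. If $|\log(N_n/N_n')|\to\infty$, their Fourier supports are eventually disjoint. Otherwise we may assume that the dyadic ratio $N_n/N_n'$ is constant. The inner product is then
\[
 N_n^{-3}\cK_{N_n}^{\varphi_1}(t_n'-t_n,x_n'-x_n)+o(1)
\]
for a fixed $\varphi_1\in C_c^\infty$. If $N_n^2|t_n'-t_n|\to\infty$, this tends to zero by Lemma~\ref{kernel}(ii). If $N_n^2|t_n'-t_n|$ is bounded, then $N_n\dist(x_n,x_n')\to\infty$. In that case it tends to zero by the Poisson formula \eqref{poisson} and Schwartz decay.

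So the functions $\psi_n(0)$, one for each class, are asymptotically orthonormal in $H^{-1}$. By \eqref{visible} and Bessel's inequality, the number of classes is at most $2E/c^2$. With Step 2 this gives $\ell\le C$.
\end{proof}

\section{A criterion for slow growth}

From now on $u$ is a global solution with $\cE(u)\le E$, and constants may depend on $A$, $E$ and, where it occurs, $s$. Thus $\|u\|_{Y^1(I)}\ls1$ for every $I$. By approximation, Fatou's lemma and time reversal, it suffices to prove (b) and (c) for smooth solutions and positive times.

\begin{lemma}\label{crit}
Let $s>1$, let $L\ge1$, and let $T$ be a positive integer. Put
\[
 b_n=\sup_M\ \min(1,M/L)^{1/24}\,z_M(u;[n,n+1])^2 .
\]
If $\sum_{n=0}^{T-1}b_n\ls1$, then $\|u(t)\|_{H^s}\ls\|u_0\|_{H^s}+L^{s-1}$ for $0\le t\le T$.
\end{lemma}

\begin{proof}
Let $D$ be the multiplier with symbol $\la\xi\ra^{2s}(1-\chi(\xi/L))$, and let $H(t)=\la Du(t),u(t)\ra$. Then $\|u\|_{H^s}^2\le H+CL^{2s-2}$ and $H'=2\im\la f(u),Du\ra$. Up to a constant factor, $H'$ is a signed sum of six integrals. In the $j$th of them, $D$ acts on the $j$th factor of $u\bar uu\bar uu\bar u$. Conjugated and unconjugated factors give opposite signs.

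Integrate over $[n,t]\subset[n,n+1]$ and decompose each factor dyadically. Fix the six frequencies and order them as $N_0\ge\dots\ge N_5$. Let $\Sigma$ be the corresponding signed sum of six integrals. It vanishes unless $N_0\sim N_1\gs L$. Put $y_N=\|P_Nu\|_{Y^s([n,n+1])}$ and $z_N=z_N(u;[n,n+1])$. At frequency $M$, the operator $D$ has norm $O(M^{2s})$ on $L^4$ and on $Y^0$, uniformly in $L$. So Lemma~\ref{six}(i) gives
\begin{equation}\label{S1}
 |\Sigma|\ls y_{N_0}y_{N_1}(N_5/N_2)^{1/6}z_{N_2}z_{N_3}z_{N_4}z_{N_5}.
\end{equation}
We also claim that
\begin{equation}\label{S2}
 |\Sigma|\ls y_{N_0}y_{N_1}N_2/N_0 .
\end{equation}

We may assume $N_2\ll N_0$. The four terms in which $D$ acts on a low-frequency factor gain $(N_2/N_0)^{2s}$. If both or neither of the two high-frequency factors $g_0,g_1$ are conjugated, the other two terms are covered by Lemma~\ref{six}(iii).

Otherwise those two terms have opposite signs. On frequencies $|\xi|\sim N_0$, the operator $D$ is convolution with a real even kernel $k$ on $\R^3$ satisfying $\int|y||k(y)|\,dy\ls N_0^{2s-1}$. Let $V$ be the product of the low-frequency factors. Then
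\[
 \int(Dg_0\,\bar g_1-g_0\,\overline{Dg_1})V\,dx=\int k(y)\int g_0(x-y)\bar g_1(x)\bigl(V(x)-V(x-y)\bigr)dx\,dy.
\]
Write $V(x)-V(x-y)=\int_0^1y\cdot\nabla V(x-\theta y)\,d\theta$. The gradient costs at most $CN_2$, and Lemma~\ref{six}(i) proves \eqref{S2}.

The geometric mean of \eqref{S1} and \eqref{S2} gives
\[
 |\Sigma|\ls y_{N_0}y_{N_1}(N_5/N_0)^{1/12}\max_{j\ge2}z_{N_j}^2\ls y_{N_0}y_{N_1}(N_5/N_0)^{1/24}\,b_n ,
\]
because $N_5/N_0\ls\min(1,N_j/L)$. Sum over the frequencies and use Lemma~\ref{persist}. For $t\in[n,n+1]$ we get
\[
 H(t)-H(n)\ls b_n\|u(n)\|_{H^s}^2\ls b_n\bigl(H(n)+L^{2s-2}\bigr).
\]
The discrete Gronwall inequality finishes the proof.
\end{proof}

\section{Diophantine tori: proof of Theorem \ref{main}(c)}

Let $T\ge2$ be an integer. Choose a dyadic $K\in[T^{a_1},2T^{a_1})$, where $a_1=a_1(\kappa)$ is so large that
\begin{equation}\label{choiceK}
 K^{-\nu}\le T^{-1},\qquad K^{-\beta c_0/20}\le T^{-2}.
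\end{equation}
In particular $T\le K^{\beta/20}$.

\emph{Step 1: the free solution.}
Put $\alpha_n=\sup_{N\ge K}z_N(e^{it\Delta}u_0;[n,n+1])$ for $0\le n<T$, and $\alpha_{-1}=0$. We claim that
\begin{equation}\label{lin}
 \sum_n\alpha_n^2\ls1 .
\end{equation}
Long-time Strichartz estimates on generic tori go back to \cite{DGG}. A square-summed version, also proved by $TT^*$, appears in \cite{Z}.

Fix $N\ge K$. Let $\mathcal T_n\colon L^2\to L^6L^4([n,n+1])$ be the operator $N^{-5/12}e^{it\Delta}P_{\le2N}$. Lemma~\ref{str} gives $\|\mathcal T_n\mathcal T_{n'}^*\|\ls1$. If $|n-n'|\ge2$, Lemma~\ref{kernel}(iii) gives an $L^1_{t,x}\to L^\infty_{t,x}$ bound for $\mathcal T_n\mathcal T_{n'}^*$ that gains $N^{-\beta}$ over scaling. Interpolate this with the bound from Lemma~\ref{str} for $(p,q)=\frac{19}{20}(6,4)$. The result is $\|\mathcal T_n\mathcal T_{n'}^*\|\ls N^{-\beta/20}$. By Schur's test,
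\[
 \sum_{n<T}\|\mathcal T_n\phi\|_{L^6L^4}^2\ls(1+TN^{-\beta/20})\|\phi\|_{L^2}^2\ls\|\phi\|_{L^2}^2 .
\]
Take $\phi=NP_Nu_0$ and sum over $N$ to obtain \eqref{lin}.

\emph{Step 2: the nonlinear solution.}
Let $u^\sharp=\exp(3i\int_0^t\mu)\,u$. Then $(i\partial_t+\Delta)u^\sharp=\cN(u^\sharp)$ and $z_N(u^\sharp;I)=z_N(u;I)$. Since $\mu\ls1$ and $V^2$ is an algebra, $\|u^\sharp\|_{Y^1(I)}\ls1$. Define
\[
 \zeta(I)=\sup_N\,\omega_N\,z_N(u;I),\qquad\omega_N=\min(1,N/K^2)^\nu .
\]
We will show that
\begin{equation}\label{zeta}
 \zeta([n,n+1])\ls\alpha_{n-1}+\alpha_n+T^{-1}\qquad(0\le n<T).
\end{equation}

For $n\ge1$, split $[n-1,n]$ into $K$ equal intervals. On one of them, say $[t_*-K^{-1},t_*]$, the $Z$ norm of $u$ is $O(K^{-1/6})$. For $n=0$ put $t_*=0$. Given a small $\eta>0$, split $[t_*,n+1]$ into $O(\eta^{-6})$ consecutive intervals $I_1,I_2,\dots$ with $\|u\|_{Z(I_k)}\le\eta$.

We estimate $\zeta(I_k)$. Frequencies $N<K$ contribute $O(K^{-\nu})$. For $N\ge K$, use Duhamel's formula for $u^\sharp$ from time $0$. There are four contributions; the second and third are absent when $n=0$.
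\begin{itemize}
\item The free solution contributes at most $\alpha_{n-1}+\alpha_n$.
\item Cut $[0,t_*-K^{-1}]$ into at most $T$ intervals of length at most $1$. Their points are at distance between $K^{-1}$ and $T$ from all points of $I_k$. By \eqref{far}, together they contribute $O(TK^{-\beta c_0/20})$.
\item By \eqref{near}, the interval $[t_*-K^{-1},t_*]$ contributes $O(K^{-1/3})$.
\item We have $\omega_N\min(M/N,N/M)^\nu\le\omega_M$ and $z_M(u;I_l)\le\eta$. So by \eqref{near}, each $I_l$ with $l\le k$ contributes $O(\eta\,\zeta(I_l))$.
\end{itemize}
By \eqref{choiceK}, we conclude that
\[
 \zeta(I_k)\le\alpha_{n-1}+\alpha_n+CT^{-1}+C\eta\sum_{l\le k}\zeta(I_l),
\]
where $C$ does not depend on $\eta$. Fix $\eta$ with $C\eta\le1/2$, absorb the term $l=k$, and induct on $k$. There are $O(1)$ intervals, so \eqref{zeta} follows.

\emph{Step 3: conclusion.}
By \eqref{lin} and \eqref{zeta},
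\[
 \sum_{n<T}\ \sup_{N\ge K^2}z_N(u;[n,n+1])^2\ls1 .
\]
We also have $\sum_Nz_N(u;[n,n+1])^2\ls1$ for each $n$. Hence $\sum_{n<T}\|P_{>N}u\|_{Z([n,n+1])}^6\ls1$ for $N\ge2K^2$, and \eqref{L10} gives \eqref{long}.

Finally take $L=K^2T^{24}$ in Lemma~\ref{crit}. Frequencies $M<K^2$ contribute $O(1/T)$ to each $b_n$, so $\sum_{n<T}b_n\ls1$. Therefore $\|u(t)\|_{H^s}\ls\|u_0\|_{H^s}+(K^2T^{24})^{s-1}$ on $[0,T]$. This proves (c). \qed

\section{All tori: proof of Theorem \ref{main}(b)}

\subsection{The flux through a frequency}
For real $K\ge1$ put
\[
 S=K^2(K^2+1-\Delta)^{-1},\qquad v=Su,\qquad w=u-v .
\]
Then $(1-\Delta)v=K^2w$. The kernel of $S$ is positive with mass at most $1$, so $S$ is a contraction on every $L^p$. Define
\[
 F_K(t)=\cE(v(t))+\tfrac12K^2\|w(t)\|_{L^2}^2 .
\]
Roughly, this is the energy below frequency $K$ plus $K^2$ times the mass above it. With $\gamma=1/100$, we measure the size of $u$ near frequency $K$ by
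\[
 m_K(t)^2=K^2\sum_\xi\min(1,\la\xi\ra/K)^{2+\gamma}|\hat u(t,\xi)|^2\le2E .
\]

\begin{lemma}\label{flux}
Let $m=\min_{t\in I}m_K(t)$. Then $|F_K(t_2)-F_K(t_1)|\ls m^{7/2}$ for all $t_1,t_2\in I$. If $K$ is dyadic, then also $z_K(u;I)\ls m$.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{persist} with $W(r)=\min(1,r/K)^{2+\gamma}$. For dyadic $K$ it gives $\|P_Ku\|_{Y^1}\ls m$, which proves the last assertion. In general it gives, on $I$,
\begin{equation}\label{env}
\begin{gathered}
 \|P_Nv\|_{Y^1}\ls m\min\bigl((K/N)^{1/200},\,K/N\bigr),\\
 \|w\|_{Y^0}\ls\frac mK,\qquad\|P_Nw\|_{Y^0}\ls\frac mK\min(1,N/K)^{1/2}.
\end{gathered}
\end{equation}
We also have $\|w\|_{Y^1}\ls1$, so $\sum_NN^\theta\|P_Nw\|_{Y^0}\ls(m/K)^{1-\theta}$ for $0<\theta<1$. Lemma~\ref{str} and dyadic summation now give
\begin{equation}\label{norms}
\begin{gathered}
 \|v\|_{L^\infty_{t,x}}\ls mK^{1/2},\qquad\|v\|_{L^{9/2}L^\infty}+\|v\|_{L^{45/4}_{t,x}}\ls mK^{1/18},\\
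 \|w\|_{L^5_{t,x}}\ls(m/K)^{1/2},\qquad\|w\|_{L^6L^4}\ls(m/K)^{7/12}.
\end{gathered}
\end{equation}

Next we compute $F_K'$. Since $(1-\Delta)v=K^2w$,
\[
 F_K'=K^2\re\la w,\partial_tu\ra+\re\la f(v),\partial_tv\ra .
\]
Here $i\partial_tu=-\Delta u+f(u)$ and $i\partial_tv=K^2w-v+Sf(u)$. The quantities $\la w,\Delta u\ra$, $\la f(v),v\ra$ and $\la f(v),Sf(v)\ra$ are real. Therefore
\begin{equation}\label{Fprime}
 F_K'=\im\la f(u)-f(v),\,K^2w+Sf(v)\ra .
\end{equation}

We have $|f(u)-f(v)|\ls|w|^5+|v|^4|w|$. By \eqref{norms}, the time integral of the term containing $Sf(v)$ is
\[
 \ls\|v\|_{L^\infty_{t,x}}^5\|w\|_{L^5_{t,x}}^5+\|v\|_{L^{45/4}_{t,x}}^9\|w\|_{L^5_{t,x}}\ls m^{15/2}+m^{19/2}.
\]
For the other term in \eqref{Fprime}, we have pointwise
\begin{align*}
 \im\bigl((f(u)-f(v))\bar w\bigr)&=(|u|^4-|v|^4)\im(v\bar w)\\
 &=2\im(|v|^2v^2\bar w^2)+O(|v|^3|w|^3+|v||w|^5).
\end{align*}
The two error terms satisfy
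\begin{align*}
 K^2\iint|v|^3|w|^3&\le K^2\|v\|_{L^{9/2}L^\infty}^3\|w\|_{L^\infty L^2}\|w\|_{L^6L^4}^2\ls m^{31/6},\\
 K^2\iint|v||w|^5&\le K^2\|v\|_{L^\infty_{t,x}}\|w\|_{L^5_{t,x}}^5\ls m^{7/2}.
\end{align*}

It remains to bound $K^2\int_{t_1}^{t_2}\!\int|v|^2v^2\bar w^2$. Give the two factors $\bar w$ dyadic frequencies $N_0,N_1$, and the other four factors frequencies $N_2\ge\dots\ge N_5$. Let $N_*=\max(N_0,N_1,N_2)$. Both factors $w$ are conjugated, so parts (i) and (iii) of Lemma~\ref{six} apply. Together they gain the factor
\[
 \min\bigl((N_5/N_2)^{1/6},\,N_2/N_*\bigr)\le(N_5/N_*)^{1/12}.
\]
By \eqref{env}, this dyadic piece contributes
\begin{align*}
 &\ls m^6\Bigl(\frac{N_5}{N_*}\Bigr)^{1/12}\Bigl(\frac K{N_5}\Bigr)^{1/50}\prod_{j=0,1}\min\Bigl(1,\frac{N_j}K\Bigr)^{1/2}\\
 &\le m^6\Bigl(\frac{N_5}{N_*}\Bigr)^{1/20}\Bigl(\frac K{N_*}\Bigr)^{1/50}\prod_{j=0,1}\min\Bigl(1,\frac{N_j}K\Bigr)^{1/2}.
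\end{align*}
The sum over $N_2,\dots,N_5$ is
\[
 \ls m^6\prod_{j=0,1}(K/N_j)^{1/100}\min(1,N_j/K)^{1/2},
\]
and the sum of this over $N_0,N_1$ is $O(m^6)$. Since $m\ls1$, the lemma follows.
\end{proof}

\subsection{An inequality for the energy tail}
For $x\in\R$ and integers $n\ge0$ define
\[
 G_n(x)=\frac12\int_n^{n+1}\sum_\xi\frac{\la\xi\ra^4}{e^{2x}+\la\xi\ra^2}|\hat u(t,\xi)|^2\,dt .
\]
This function is smooth and nonincreasing, takes values in $[0,E]$, and tends to $0$ as $x\to\infty$. For a smooth Lipschitz function $G$ put
\[
 \cD G(x)=\gamma\int_0^\infty e^{-\gamma r}\bigl(G(x-r)-G(x)\bigr)dr=-\int_0^\infty e^{-\gamma r}G'(x-r)\,dr .
\]

\begin{lemma}\label{lemHJ}
For $K=e^x\ge1$ we have
\begin{equation}\label{mD}
 \int_n^{n+1}m_K(t)^2\,dt\ls\cD G_n(x).
\end{equation}
Moreover, there is $C_0=C_0(A,E)$ such that for all $n\ge0$ and $x\in\R$,
\begin{equation}\label{HJ}
 G_{n+1}(x)-G_n(x)\le C_0\bigl(\cD G_{n+1}(x)\bigr)^{7/4}+C_0e^{-x}.
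\end{equation}
\end{lemma}

\begin{proof}
In $-G_n'(x-r)$, the weight of $|\hat u(t,\xi)|^2$ is
\[
 \frac{k^2\la\xi\ra^4}{(k^2+\la\xi\ra^2)^2},\qquad k=Ke^{-r}.
\]
Integrate it against $e^{-\gamma r}dr$. If $\la\xi\ra\ge K$, the range $0\le r\le1$ contributes $\gs K^2$. If $\la\xi\ra\le K$, the range $0\le r-\log(K/\la\xi\ra)\le1$ contributes $\gs\la\xi\ra^2(\la\xi\ra/K)^\gamma$. This proves \eqref{mD}.

For $x<0$, \eqref{HJ} holds as soon as $C_0\ge E$. Let $x\ge0$. The quadratic part of $F_K$ has symbol $\frac12K^2\la\xi\ra^2/(K^2+\la\xi\ra^2)$. By conservation of $\cE$,
\[
 G_n(x)=\cE(u_0)-\int_n^{n+1}F_K(t)\,dt-\frac16\int_n^{n+1}\!\!\int(|u|^6-|v|^6).
\]
By \eqref{L10}, the last term is $O(\|w\|_{L^2_{t,x}}\|u\|_{L^{10}_{t,x}}^5)=O(K^{-1})$. Subtract this identity from the one for $n+1$, and apply Lemma~\ref{flux} on $I=[n,n+2]$. On that interval $m^2\ls\cD G_{n+1}(x)$, by \eqref{mD}. This gives \eqref{HJ}.
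\end{proof}

\subsection{Comparison with a slow travelling wave}
Put
\[
 \sigma=\min(\gamma/2,\,s-1),\qquad K_0=(1+\|u_0\|_{H^s})^{1/(s-1)}.
\]
By Lemma~\ref{persist} and interpolation between $H^1$ and $H^s$,
\begin{equation}\label{initial}
 G_0(x)\le e^{-\sigma x}\sup_{0\le t\le1}\|u(t)\|_{H^{1+\sigma/2}}^2\ls(K_0e^{-x})^\sigma .
\end{equation}

For $0<\eps\le1$ define
\[
 p(y)=\frac{\eps}{1+e^{\sigma y}},\qquad\Psi(y)=\int_y^\infty p .
\]
The function $p$ is decreasing, and $p(y-r)\le e^{\sigma r}p(y)$ for $r\ge0$. Hence
\begin{equation}\label{bar1}
 \cD\Psi(y)\le200\,p(y),\qquad\Psi(y)-\Psi(y+\lambda)\ge\tfrac12\lambda\,p(y)\quad(0\le\lambda\le1).
\end{equation}
Writing $y_+=\max(y,0)$, we also have
\begin{equation}\label{bar2}
 \min\bigl(p(y),\Psi(y)\bigr)\ge\tfrac\eps2e^{-\sigma y_+},\qquad-\tfrac\eps2y\le\Psi(y)\le\sigma^{-1}e^{-\sigma y}.
\end{equation}

Fix an integer $T\ge1$. Let $C_1=2C_0(200^{7/4}+1)$, and choose
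\[
 \eps=C_1^{-4/3}T^{-4/7},\qquad\lambda=C_1\eps^{3/4}=T^{-3/7},\qquad x_0=\log K_0+\frac{2E+C_2}\eps,
\]
where $C_2=C_2(A,E,s)$ is large. We claim that
\begin{equation}\label{compare}
 G_n(x)\le\Psi(x-x_0-\lambda n)\qquad(n\ge0,\ x\in\R).
\end{equation}

Consider any $n$ and $x$ at which \eqref{compare} fails, and put $y=x-x_0-\lambda n$. Then $\Psi(y)<E$, so $y>-2E/\eps$ by \eqref{bar2}. It follows that
\begin{equation}\label{xlarge}
 K_0e^{-x}\le e^{-C_2/\eps}e^{-y_+}.
\end{equation}
For $n=0$, \eqref{initial} and \eqref{xlarge} give $G_0(x)\le Ce^{-\sigma C_2/\eps}e^{-\sigma y_+}$. If $C_2$ is large, this is at most $\Psi(y)$ for every $\eps\le1$. So \eqref{compare} holds for $n=0$.

Suppose that \eqref{compare} holds for $n-1$ and fails for $n$. The function $G_n(x)-\Psi(x-x_0-\lambda n)$ tends to $-\infty$ as $x\to-\infty$, and to $0$ as $x\to\infty$. So it attains a positive maximum at some $x$. Let $y=x-x_0-\lambda n$. By maximality,
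\[
 G_n(x-r)-G_n(x)\le\Psi(y-r)-\Psi(y)\qquad(r\ge0).
\]
Hence $\cD G_n(x)\le200\,p(y)$, by \eqref{bar1}. For $C_2$ large, \eqref{xlarge} and \eqref{bar2} give $e^{-x}\le\eps^{3/4}p(y)$. Since $p\le\eps$, inequality \eqref{HJ} yields
\[
 G_n(x)-G_{n-1}(x)\le C_0(200^{7/4}+1)\eps^{3/4}p(y)=\tfrac12\lambda\,p(y).
\]
On the other hand, the induction hypothesis and \eqref{bar1} give
\[
 G_n(x)-G_{n-1}(x)>\Psi(y)-\Psi(y+\lambda)\ge\tfrac12\lambda\,p(y).
\]
This contradiction proves \eqref{compare}.

\subsection{Conclusion}
Let
\[
 K_*=e^{x_0+\lambda T}\le K_0\exp(CT^{4/7}).
\]
For $n\le T$, \eqref{compare} and \eqref{bar2} give $G_n(x)\ls(K_*e^{-x})^\sigma$ for all $x$. Since $\sigma<\gamma$, the same bound holds for $\cD G_n(x)$. By \eqref{mD} and the last assertion of Lemma~\ref{flux},
\[
 z_M(u;[n,n+1])^2\ls\min\bigl(1,(K_*/M)^\sigma\bigr).
\]
Take $L=K_*T^{24+1/\sigma}$ in Lemma~\ref{crit}. If $M\ge K_*T^{1/\sigma}$, then $z_M^2\ls1/T$. Otherwise $(M/L)^{1/24}\le1/T$. Thus $b_n\ls1/T$ for every $n<T$, and the lemma gives
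\[
 \sup_{0\le t\le T}\|u(t)\|_{H^s}\ls\|u_0\|_{H^s}+L^{s-1}\ls(1+\|u_0\|_{H^s})\exp(CT^{4/7}).
\]
This proves (b) and completes the proof of Theorem~\ref{main}. \qed

\begin{thebibliography}{99}

\bibitem{B96} J.~Bourgain, \emph{On the growth in time of higher Sobolev norms of smooth solutions of Hamiltonian PDE}, Int. Math. Res. Not. (1996), 277--304.

\bibitem{B07} J.~Bourgain, \emph{On Strichartz's inequalities and the nonlinear Schr\"odinger equation on irrational tori}, Ann. of Math. Stud. 163 (2007), 1--20.

\bibitem{BGHM} P.~Buterus, F.~G\"otze, T.~Hille and G.~Margulis, \emph{Distribution of values of quadratic forms at integral points}, Invent. Math. 227 (2022), 857--961.

\bibitem{CW} M.~Chen and H.~Wang, \emph{Global well-posedness for the energy-critical focusing NLS on $\T^3$}, arXiv:2611.07740.

\bibitem{CKSTT} J.~Colliander, M.~Keel, G.~Staffilani, H.~Takaoka and T.~Tao, \emph{Global well-posedness and scattering for the energy-critical nonlinear Schr\"odinger equation in $\R^3$}, Ann. of Math. 167 (2008), 767--865.

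\bibitem{D} Y.~Deng, \emph{On growth of Sobolev norms for energy critical NLS on irrational tori: small energy case}, Comm. Pure Appl. Math. 72 (2019); arXiv:1702.05617.

\bibitem{DGG} Y.~Deng, P.~Germain and L.~Guth, \emph{Strichartz estimates for the Schr\"odinger equation on irrational tori}, J. Funct. Anal. 273 (2017), 2846--2869.

\bibitem{G} F.~G\"otze, \emph{Lattice point problems and values of quadratic forms}, Invent. Math. 157 (2004), 195--226.

\bibitem{HHK} M.~Hadac, S.~Herr and H.~Koch, \emph{Well-posedness and scattering for the KP-II equation in a critical space}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 26 (2009), 917--941.

\bibitem{HTT} S.~Herr, D.~Tataru and N.~Tzvetkov, \emph{Global well-posedness of the energy-critical nonlinear Schr\"odinger equation with small initial data in $H^1(\T^3)$}, Duke Math. J. 159 (2011), 329--349.

\bibitem{IP} A.~D.~Ionescu and B.~Pausader, \emph{The energy-critical defocusing NLS on $\T^3$}, Duke Math. J. 161 (2012), 1581--1612.

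\bibitem{KV} R.~Killip and M.~Vi\c san, \emph{Scale invariant Strichartz estimates on tori and applications}, Math. Res. Lett. 23 (2016), 445--472.

\bibitem{K} B.~Kwak, \emph{Global well-posedness of the energy-critical nonlinear Schr\"odinger equations on $\T^d$}, arXiv:2411.18163.

\bibitem{S1} N.~Strunk, \emph{Strichartz estimates for Schr\"odinger equations on irrational tori in two and three dimensions}, arXiv:1401.6080.

\bibitem{S2} N.~Strunk, \emph{Global well-posedness of the energy-critical defocusing NLS on rectangular tori in three dimensions}, arXiv:1411.7886.

\bibitem{Z} X.~Zhu, \emph{Polynomial upper bounds on Sobolev norms for the 4D energy-critical NLS on irrational tori: the small-energy case}, arXiv:2612.00977.

\end{thebibliography}

\end{document}
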